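\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=75pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Af}{\mathbb{A}_{\mathrm{fin}}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

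\begin{document}

\title{On winding elements and the rank zero quotients of modular Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G18, 14G35, 11F67}
\keywords{Winding quotients, Cuspidal groups, Modular symbols}

\begin{abstract}
Let $X_G$ be the modular curve of an untwisted open subgroup $G$ of $\GL_2(\Zh)$ which contains the scalars and has surjective determinant. For all but finitely many $G$, we show that the Jacobian of $X_G$ has a non-zero quotient of analytic rank zero if and only if there are two points of $\bP^1(\Zh)$ which no element of $G$ interchanges. The main step is to show that the winding elements of a given depth, taken at all levels together, satisfy only finitely many non-trivial relations.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $G$ be an open subgroup of $\GL_2(\Zh)$ which contains the scalars and satisfies $\det G=\Zh^\times$. We call such a group \textit{admissible}. Let $X_G$ be the associated modular curve over $\Q$ and let $J_G$ be its Jacobian. Up to isogeny, every simple factor of $J_G$ is the abelian variety $A_f$ of a newform $f$ of weight $2$ and trivial character. We write $J_G^e$ for the largest abelian subvariety of $J_G$ whose simple factors all satisfy $L(f,1)\neq 0$. It is isogenous to the \textit{winding quotient} of $J_G$, and $J_G^e(\Q)$ is finite by Kolyvagin--Logachev and Kato \cite{KL89, Ka04}. So if $J_G^e\neq 0$, then $X_G$ has a non-constant map to an abelian variety with finitely many rational points.

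Mazur \cite{M77} used the Eisenstein ideal of prime level $N$ for two purposes. One was to show that the rational torsion of $J_0(N)$ is cuspidal. In this direction, Yoo \cite{Yoo15} proved that every Eisenstein maximal ideal of square-free level is in the support of the cuspidal group, and a proof of the generalized Ogg conjecture has recently appeared \cite{NNWZZ}. The other was to find a quotient of rank zero, which is the starting point of his method for determining rational points. Such a quotient has since been produced for one family of curves at a time: see Darmon--Merel \cite{DM97}, Lemos \cite{Le19} and Le Fourn--Lemos \cite{LL21}, and Mayle--Rouse \cite{MR26} for the use of elliptic quotients in small level. On the other hand, Chen's isogeny \cite{Ch98} shows that $J_G^e=0$ when $X_G=X_{\mathrm{ns}}^+(p)$. In this paper, we determine which of the two behaviors occurs for a general group $G$.

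We say that $G$ is \textit{generously transitive} if any two points of $\bP^1(\Zh)$ are interchanged by some element of $G$. By compactness, it is the same to ask this on $\bP^1(\Z/N\Z)$ for all $N$. Let $t(G)$ be the product of the primes $p\geq 7$ which divide the level of $G$ although $G\to\GL_2(\F_p)$ is surjective. We call $G$ \textit{untwisted} if $t(G)=1$. For instance, the agreeable groups of Zywina \cite{Zy22} are admissible and untwisted.

\begin{thm}[Main theorem]\label{thm:main}
Fix an integer $t\geq 1$. For all but finitely many admissible groups $G$ with $t(G)=t$, the following are equivalent:
\begin{enumerate}
\item $J_G^e\neq 0$;
\item some factor $A_f$ of $J_G$ comes from a newform $f$ with root number $+1$;
\item $G$ is not generously transitive.
\end{enumerate}
\end{thm}

In \S\ref{sec:winding}, we attach a positive integer, the \textit{depth}, to a pair of points of $\bP^1(\Zh)$ in general position. A $G$-invariant function $\xi$ on the set $\cP_d$ of pairs of depth $d$ then defines a modular symbol $e(\xi)$ on $X_G$, which generalizes Mazur's winding element. We also prove there that (2) implies (3) for every $G$. In \S\ref{sec:orbits}, we bound the index of a group with large orbits. This is enough to treat the intransitive groups, with no condition on $t(G)$, in \S\ref{sec:cuspidal}.

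\begin{thm}\label{thm:cusp}
For every $n\geq 1$ there is a constant $g_0$ with the following property. If $G$ is admissible, the genus of $X_G$ exceeds $g_0$, and the cusps of $X_G$ form more than one Galois orbit, then $J_G^e$ contains the class of a rational cuspidal divisor whose order is greater than $n$.
\end{thm}

When $G$ is transitive, there is no non-zero rational cuspidal divisor of degree $0$, and a different argument is needed. It is supplied by the following result, proved in \S\ref{sec:relations}. We call $\xi$ \textit{odd} if $\xi(y,x)=-\xi(x,y)$.

\begin{thm}\label{thm:relations}
For every $d\geq 1$ there is a finite dimensional space $\cN_d$ of locally constant functions on $\cP_d$ with the following property. If $G$ is any admissible group and $\xi$ is an odd $G$-invariant function on $\cP_d$ with $e(\xi)=0$, then $\xi\in\cN_d$.
\end{thm}

This is related to the linear independence of Hecke translates of the winding element of $X_0(N)$, due to Merel and Parent \cite{Me96, Pa99}. Our proof is different from theirs and rests on Selberg's spectral gap. In \S\ref{sec:generous}, we show that generous transitivity can be tested on pairs of bounded depth. The main theorem is deduced in \S\ref{sec:proof}.

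\begin{rem}
We record what is not proved here. Theorem \ref{thm:main} locates the curves for which a winding quotient is available. It does not determine the rational points on the other curves, so it does not answer Serre's uniformity question. For those curves we obtain odd analytic rank; that every factor has positive Mordell--Weil rank would follow from the Birch and Swinnerton-Dyer conjecture. The finitely many exceptions, which include $X_0(2)$, are not computed. Finally, the dependence on $t$ is not removed. A statement uniform in $t$ would require non-vanishing results for individual quadratic twists, of arbitrary conductor, of a fixed finite set of newforms.
\end{rem}

\subsection{Notation}\label{sec:notation}
Let $K:=\PGL_2(\Zh)=\prod_p K_p$ and $\Gamma:=\PSL_2(\Z)\subset K$. We write $K(n)$ (resp.\ $K_p(n)$) for the image in $K$ (resp.\ $K_p$) of the matrices congruent to $1$ modulo $n$. Unless stated otherwise, an admissible group $G$ is viewed as a subgroup of $K$. Its images in $K_p$ and $\PGL_2(\F_p)$ are denoted by $G_p$ and $G(p)$, and $\Gamma_G:=G\cap\Gamma$. By strong approximation,
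$$
\PGL_2(\Af)=G\cdot\PGL_2^+(\Q)\quad\text{and}\quad \Gamma_G\backslash\Gamma=G\backslash K.
$$
The complex points of $X_G$ form the compactification of $\Gamma_G\backslash\mathfrak H$, where $\mathfrak H$ is the upper half plane. Two cusps $\alpha,\beta\in\bP^1(\Q)$ are Galois conjugate on $X_G$ exactly when they lie in the same $G$-orbit of $\bP^1(\Zh)$.

For a newform $f$, let $\pi_f=\otimes_p\pi_{f,p}$ be the associated representation of $\PGL_2(\Af)$. By Eichler--Shimura theory,
$$
H^0(X_G(\C),\Omega^1)=\bigoplus_f\pi_f^G,
$$
and the summands indexed by the Galois conjugates of $f$ make up the cotangent space of the $A_f$-isotypic part of $J_G$. The condition $L(f,1)\neq 0$ depends only on the Galois orbit of $f$ \cite{Sh77}.

We use Dickson's classification in the following form \cite[\S 2]{Se72}. A subgroup of $\PGL_2(\F_p)$ which does not contain $\PSL_2(\F_p)$ fixes a point of $\bP^1(\F_p)$, or lies in the normalizer of a torus, or has order at most $60$. The normalizer of a split torus preserves a set of two points. The normalizer of a non-split torus acts on $\bP^1(\F_p)$ as the symmetry group of a regular $(p+1)$-gon.

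All compact homogeneous spaces carry their invariant probability measures, denoted by $\vol$, and $\|\cdot\|$ is the $L^2$-norm. Euler's function is denoted by $\varphi$.

\section{Winding elements}\label{sec:winding}
Represent $x,y\in\bP^1(\Zh)=\prod_p\bP^1(\Q_p)$ by primitive vectors. We say that $(x,y)$ has \textit{depth} $d\geq 1$ if the determinant of these two vectors generates $d\Zh$. The pairs of depth $d$ with $x=\infty$ are the pairs $(\infty,a/d)$ with $a\in\Zh$ prime to $d$. Hence $K$ acts transitively on the set $\cP_d=\prod_p\cP_{d,p}$ of all pairs of depth $d$.

Let $A$ be the diagonal torus of $\PGL_2$ and let $a(u):=\mat u001$. The map $h\mapsto(h\infty,h0)$ identifies $\PGL_2(\Af)/A(\Af)$ with $\bigcup_d\cP_d$. This union is dense in $\bP^1(\Zh)^2$. We say that $G$ \textit{reverses} $(x,y)$ if $(y,x)\in G\cdot(x,y)$. The reversed pairs form a closed set, so $G$ is generously transitive if and only if it reverses every pair in $\bigcup_d\cP_d$.

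Let $\cE_d:=\cP_d\cap\bP^1(\Q)^2$. The group $\Gamma$ acts freely on $\cE_d$, with $\varphi(d)$ orbits. For a $G$-invariant function $\xi:\cP_d\to\R$, we define the \textit{winding element}
$$
e(\xi):=\sum_{(\alpha,\beta)\in\Gamma_G\backslash\cE_d}\xi(\alpha,\beta)\,\{\alpha,\beta\}\ \in\ H_1(X_G(\C),\text{cusps};\R),
$$
where $\{\alpha,\beta\}$ is the class of the geodesic from $\alpha$ to $\beta$.

\begin{prop}\label{prop:period}
If $L(f,1)=0$, then $\int_{e(\xi)}\eta=0$ for all $\eta\in\pi_f^G$.
\end{prop}

\begin{proof}
We may assume that $\xi=\one_\Omega$, where $\Omega$ is the $G$-orbit of $(h\infty,h0)$. For $u\in\Zh^\times$, write $h\,a(u)^{-1}=k\gamma_u$ with $k\in G$ and $\gamma_u\in\PGL_2^+(\Q)$. Then $u\mapsto(\gamma_u\infty,\gamma_u0)$ is a well-defined map
$$
\Zh^\times\longrightarrow\Gamma_G\backslash(\Omega\cap\cE_d).
$$
It is surjective because $\Af^\times=\Q_{>0}^\times\times\Zh^\times$. Two elements $u$ and $u'$ have the same image if and only if $a(u/u')\in(h^{-1}Gh\cap A(\Af))\cdot a(\Q^\times_{>0})$. So all the fibers have the same measure.

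Let $\phi$ be the automorphic form attached to $\eta$. Up to a constant factor, the integral of $\eta$ from $\gamma_u\infty$ to $\gamma_u0$ is $\int_0^\infty\phi(a(y)_\infty\,a(u)h^{-1})\,d^\times y$. Averaging over $u$, we find that $\int_{e(\xi)}\eta$ is a constant multiple of the value at $s=1/2$ of
$$
\int_{\A^\times/\Q^\times}\phi(a(u)h^{-1})\,|u|^{s-1/2}\,d^\times u.
$$
By Jacquet--Langlands \cite[\S 11]{JL70}, this is the completed $L$-function of $f$ at $s+1/2$ multiplied by an entire function.
\end{proof}

Next we compute the boundary of $e(\xi)$. Let $\xi_1(x)$ and $\xi_2(x)$ be the averages of $\xi(x,y)$ and $\xi(y,x)$ over the points $y$ with $(x,y)\in\cP_d$. These are $G$-invariant functions on $\bP^1(\Zh)$ with the same integral.

\begin{lem}\label{lem:boundary}
The coefficient in $\partial e(\xi)$ of a cusp $\alpha$ of width $w$ is $w\varphi(d)(\xi_2(\alpha)-\xi_1(\alpha))$. In particular, $\partial e(\xi)$ is Galois invariant, and it vanishes if $G$ is transitive on $\bP^1(\Zh)$.
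\end{lem}

\begin{proof}
Write $\alpha=\gamma\infty$ with $\gamma\in\Gamma$. The terms of $e(\xi)$ starting at this cusp are indexed by the pairs $(\gamma\infty,\gamma(a/d))$, where $a$ runs over the $w\varphi(d)$ classes modulo $wd$ which are prime to $d$. The function $a\mapsto\xi(\gamma\infty,\gamma(a/d))$ is continuous and has period $wd$, so the sum of its values on these classes is $w\varphi(d)\xi_1(\alpha)$. The terms ending at the cusp are counted in the same way. Galois conjugate cusps have the same width, which gives the invariance. If $G$ is transitive, then $\xi_1$ and $\xi_2$ are equal constants.
\end{proof}

\begin{prop}\label{prop:sign}
If $G$ is generously transitive and $\pi_f^G\neq 0$, then the root number of $f$ is $-1$.
\end{prop}

\begin{proof}
The local zeta integral divided by the local $L$-factor, evaluated at the center, is a non-zero $A(\Q_p)$-invariant linear form $\lambda_p$ on $\pi_{f,p}$. Let $S:=\mat 0{-1}10$. The local functional equation \cite[Theorem 2.18]{JL70} says that $\lambda_p\circ\pi_{f,p}(S)=\epsilon_p\lambda_p$, where $\epsilon_p$ is the local root number. Let $\lambda:=\otimes_p\lambda_p$, choose a non-zero $v\in\pi_f^G$, and put
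$$
\Phi(h\infty,h0):=\lambda(\pi_f(h^{-1})v).
$$
This is a $G$-invariant function on $\bigcup_d\cP_d$, and it is not identically zero because $\pi_f$ is irreducible. It satisfies $\Phi(y,x)=(\prod_p\epsilon_p)\,\Phi(x,y)$. Since $G$ reverses every pair, we get $\prod_p\epsilon_p=1$. The archimedean root number in weight $2$ is $-1$.
\end{proof}

\section{Groups with large orbits}\label{sec:orbits}

\begin{prop}\label{prop:orbits}
Let $c>0$ and $d\geq 1$. Let $G$ be an admissible group such that
\begin{enumerate}
\item every $G$-orbit on $\bP^1(\Zh)$ has measure at least $c$;
\item some $G$-orbit on $\cP_d$ has measure at least $c$.
\end{enumerate}
Then $[K:G]$ is bounded in terms of $c$ and $d$.
\end{prop}

We first treat one prime at a time.

\begin{lem}\label{lem:localorbits}
Let $H$ be a closed subgroup of $K_p$. Suppose that all its orbits on $\bP^1(\Q_p)$, and one of its orbits on $\cP_{d,p}$, have measure at least $c$. Then $[K_p:H]$ is bounded in terms of $p$, $c$ and $d$.
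\end{lem}

\begin{proof}
Suppose that $H_n$ is a sequence of such groups with index tending to infinity, and choose $z_n\in\cP_{d,p}$ with $\vol(H_nz_n)\geq c$. After passing to a subsequence, $z_n$ converges to a point $z$, and there is a closed subgroup $H$ such that $H_nK_p(p^k)=HK_p(p^k)$ for $n\geq k$. An orbit of $H$ is the decreasing intersection of the corresponding orbits of the groups $HK_p(p^k)$, and $HK_p(p^k)z$ contains $H_nz_n$ for large $n$. Hence $H$ satisfies the hypotheses of the lemma as well.

Since $\cP_{d,p}$ has dimension $2$, the $p$-adic Lie group $H$ has dimension at least $2$. If the dimension were $2$, its Lie algebra would be a Borel subalgebra, and $H$ would fix a point of $\bP^1(\Q_p)$. This is excluded, so $H\supseteq K_p(p^m)$ for some $m\geq 2$. For $n>m$, the group $H_n\cap K_p(p^m)$ therefore surjects onto $K_p(p^m)/K_p(p^{m+1})$. Every element of $K_p(p^{m+1})$ is a $p$-th power in the pro-$p$ group $K_p(p^m)$, and so lies in its Frattini subgroup. Thus $H_n\supseteq K_p(p^m)$, a contradiction.
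\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:orbits}]
If $p\nmid d$, then $G(p)$ has order at least $cp(p+1)$, and each of its orbits on $\bP^1(\F_p)$ has at least $c(p+1)$ points. By Dickson's classification, there is a finite set of primes $V\supseteq\{2,3,5\}$, depending only on $c$ and $d$, such that $G(p)\supseteq\PSL_2(\F_p)$ for $p\notin V$. For the rest of the proof we view $G$ inside $\GL_2(\Zh)$. By a lemma going back to Serre (see \cite[Proposition 3.2]{BELOV}), $G$ contains the subgroup $\prod_{p\notin V}\SL_2(\Z_p)$.

Let $G_V$ be the image of $G$ in $\prod_{p\in V}\GL_2(\Z_p)$. Its intersection with $\prod_{p\in V}(1+pM_2(\Z_p))$ has bounded index in $G_V$. This intersection is the product of its projections, because the factors are pro-$p$ groups for distinct primes $p$. Each projection has bounded index in $\GL_2(\Z_p)$, by Lemma \ref{lem:localorbits} applied to $G_p$. So $G_V$ has bounded index in a topologically finitely generated group, and there are only finitely many possibilities for it.

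For each possibility, the closed commutator subgroup of $G_V$ is open in $\prod_{p\in V}\SL_2(\Z_p)$. It is contained in the image of $G\cap\SL_2(\Zh)$. Therefore $[K:G]=[\SL_2(\Zh):G\cap\SL_2(\Zh)]$ is bounded.
\end{proof}

\section{The order of a cuspidal divisor}\label{sec:cuspidal}
In this section we prove Theorem \ref{thm:cusp}. As in Mazur's work, we detect a winding element through the class of its boundary. We do not compute the order of this class. Instead we bound it from below by Abramovich's theorem \cite[Theorem 0.1]{Ab96}, which says that a non-constant meromorphic function on $X_G(\C)$ has degree at least $\frac{7}{800}[K:G]$.

\begin{proof}[Proof of Theorem \ref{thm:cusp}]
Let $c:=\frac{7}{800n}$. By assumption, $G$ is not transitive on $\bP^1(\Zh)$. Let $O$ be an orbit of the smallest measure. Given any two points of $\bP^1(\Zh)$, there is a third one which forms a pair of depth $1$ with each of them, since $\bP^1(\F_p)$ has at least three points. Hence there is a pair $(x,y)\in\cP_1$ with $x\in O$ and $y\notin O$. Let $\Omega$ be its $G$-orbit.

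We claim that $\vol(\Omega)<c$ if $[K:G]$ is large enough, and in particular if the genus is large enough. If $\vol(O)<c$, this holds because $\vol(\Omega)\leq\vol(O)$. Otherwise it follows from Proposition \ref{prop:orbits}.

Since $\Gamma_G\backslash\cE_1=G\backslash K$, the winding element $e(\one_\Omega)$ has $[K:G]\vol(\Omega)$ terms. They start at cusps in $O$ and end at cusps outside $O$. So the cuspidal divisor $D:=\partial e(\one_\Omega)$ is the difference of two effective divisors of degree $[K:G]\vol(\Omega)$ with disjoint supports. It is rational by Lemma \ref{lem:boundary}. If $mD$ is principal with $m\geq 1$, then Abramovich's theorem gives $m\cdot\vol(\Omega)\geq\frac7{800}$, and hence $m>n$.

Under the Abel--Jacobi map, the class of $D$ is the image of the linear form $\eta\mapsto\int_{e(\one_\Omega)}\eta$. By Proposition \ref{prop:period}, this form lies in the Lie algebra of $J_G^e$. So the class of $D$ lies in $J_G^e$.
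\end{proof}

\section{Relations among winding elements}\label{sec:relations}
In this section we prove Theorem \ref{thm:relations}. We fix $d$, and all constants depend only on $d$.

We regard $\ell\in\cE_d$ as an oriented geodesic in $\mathfrak H$. The vertical ones end at the points $a/d$ with $a\in\Z$ prime to $d$. The others are semicircles of diameter $d/(bb')$, where $b$ and $b'$ are the denominators of the end points. So these geodesics form a locally finite family, and none of them meets the $\Gamma$-orbit of
$$
z_0:=-\tfrac1{2d}+id.
$$
For $\delta\in\Gamma$, let $\iota(\ell,\delta)\in\{0,\pm1\}$ be the intersection number of $\ell$ with a path from $z_0$ to $\delta z_0$. For a locally constant function $\xi$ on $\cP_d$, we define a function on $K$ by the finite sum
$$
c_\xi(\delta)(k):=\sum_{\ell\in\cE_d}\iota(\ell,\delta)\,\xi(k\ell).
$$
Let $\cN_d$ be the space of odd locally constant functions $\xi:\cP_d\to\R$ for which there is a locally constant function $U$ on $K$ with
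\begin{equation}\label{eq:coboundary}
c_\xi(\delta)(k)=U(k\delta)-U(k)\quad\text{for all }\delta\in\Gamma\text{ and }k\in K.
\end{equation}

\begin{lem}\label{lem:coboundary}
If $\xi$ is odd and $G$-invariant, and $e(\xi)=0$, then $\xi\in\cN_d$.
\end{lem}

\begin{proof}
For $\gamma\in\Gamma$, let $U(\gamma)$ be the intersection number of the $\Gamma_G$-invariant chain $\sum_{\ell\in\cE_d}\xi(\ell)\ell$ with a path from $z_0$ to $\gamma z_0$. If $\gamma'\in\Gamma_G$, then a path from $\gamma z_0$ to $\gamma'\gamma z_0$ projects to a closed loop in $\Gamma_G\backslash\mathfrak H$, and $U(\gamma'\gamma)-U(\gamma)$ is the intersection number of $e(\xi)$ with this loop. This is zero. So $U$ is a function on $\Gamma_G\backslash\Gamma=G\backslash K$. The identity (\ref{eq:coboundary}) holds for $k\in\Gamma$ by definition, and for all $k$ by $G$-invariance.
\end{proof}

It remains to show that $\cN_d$ is finite dimensional. For a positive multiple $m$ of $d$, let $P_m$ be the orthogonal projection of $L^2(\cP_d)$ onto the functions of $(x,y)$ which depend only on $x$ and on $y$ modulo $md$. Let $P_m'$ be defined in the same way with the roles of $x$ and $y$ exchanged.

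\begin{lem}\label{lem:almost}
There is a multiple $m$ of $d$ such that $\|\xi-P_m\xi\|\leq\frac14\|\xi\|$ for all $\xi\in\cN_d$.
\end{lem}

\begin{proof}
Let $S:=\mat0{-1}10$ and $T:=\mat1101$. By Selberg's theorem \cite{Se65}, the group $\Gamma$ has property $(\tau)$ with respect to its congruence subgroups \cite[\S\S 4.3--4.4]{Lu94}. That is, there is a constant $\kappa$ such that
$$
\|v\|\leq\kappa\max(\|Sv-v\|,\|Tv-v\|)
$$
whenever $v$ is orthogonal to the invariant vectors in a unitary representation of a congruence quotient of $\Gamma$. We apply this to the component orthogonal to the invariants of the function $U$ in (\ref{eq:coboundary}). Each of $c_\xi(S)$ and $c_\xi(T)$ is a sum of a fixed number of functions $k\mapsto\pm\xi(k\ell)$, and these have norm $\|\xi\|$. We obtain a constant $C_1$ such that
\begin{equation}\label{eq:bounded}
\|c_\xi(\delta)\|\leq C_1\|\xi\|\quad\text{for all }\delta\in\Gamma\text{ and }\xi\in\cN_d.
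\end{equation}

For $k\in K$ and $a\in\Zh$, put $\xi_k(a):=\xi(k\infty,k(a/d))$ if $a$ is prime to $d$, and $\xi_k(a):=0$ otherwise. Let $M$ be a positive multiple of $d$. The horizontal segment from $z_0$ to $z_0+M/d$ meets only vertical geodesics. Since $\xi$ is odd,
$$
c_\xi(T^{M/d})(k)=\pm2\sum_{a=0}^{M-1}\xi_k(a).
$$
Shifting the range of summation by $j$, where $0\leq j<d$, changes at most $2d$ terms. So by (\ref{eq:bounded}) there is a constant $C_2$, independent of $M$, such that
$$
\int_K\Big|\sum_{a=0}^{M-1}\xi_k(a+j)\Big|^2dk\leq C_2\|\xi\|^2\qquad(0\leq j<d).
$$

Replacing $k$ by $k\mat ub01$, with $u\in\Zh^\times$ and $b\in\Zh$, replaces $\xi_k(a)$ by $\xi_k(ua+bd)$ and does not change the integral. We average over $u$, $b$ and $j$. For each $u$, the element $v=uj+bd$ is uniformly distributed in $\Zh$. Hence
$$
\int_K\int_{\Zh^\times}\int_{\Zh}\Big|\sum_{a=0}^{M-1}\xi_k(v+ua)\Big|^2dv\,du\,dk\leq C_2\|\xi\|^2.
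$$
By Parseval's identity on $\Zh$, the left hand side is
$$
\int_K\sum_{r\in\Q/\Z}F_M(r)\,|\widehat{\xi_k}(r)|^2\,dk,\quad\text{where}\quad F_M(r):=\int_{\Zh^\times}\Big|\sum_{a=0}^{M-1}e^{2\pi iuar}\Big|^2du.
$$
If $s\in\Q/\Z$ has order $q$, then $\int_{\Zh^\times}e^{2\pi ius}du$ has absolute value at most $1/\varphi(q)$. Expanding the square, we see that $F_M(r)$ tends to $M$ as the order of $r$ tends to infinity. So there is a multiple $m$ of $d$, depending on $M$, such that $F_M(r)\geq M/2$ whenever $mr\neq 0$.

For $a$ and $a'$ prime to $d$, the points $a/d$ and $a'/d$ of $\bP^1(\Zh)$ are congruent modulo $md$ exactly when $a\equiv a'\pmod m$. So $(P_m\xi)_k$ is the average of $\xi_k$ over the cosets of $m\Zh$. Therefore
$$
\frac{\varphi(d)}{d}\,\|\xi-P_m\xi\|^2=\int_K\sum_{mr\neq0}|\widehat{\xi_k}(r)|^2\,dk\leq\frac{2C_2}{M}\|\xi\|^2.
$$
It suffices to take $M$ large enough.
\end{proof}

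\begin{lem}\label{lem:compact}
The operator $P_mP_m'$ is compact.
\end{lem}

\begin{proof}
It is the tensor product of local operators on the spaces $L^2(\cP_{d,p})$. The measure on $\cP_{d,p}$ is proportional to the restriction of the product measure on $\bP^1(\Q_p)^2$.

If $p\mid m$, then $\cP_{d,p}$ is a finite disjoint union of products of two residue classes modulo $md$. The local operator takes the average over each of these products, so it has finite rank.

If $p\nmid m$, then the local operator first projects onto the functions $\psi$ of $y$ alone, and then averages $\psi$ over $y\not\equiv x\pmod p$. The second step fixes the constants. It kills $\psi$ if $\psi$ has mean zero on every residue class modulo $p$. If $\psi$ is a function of mean zero on $\bP^1(\F_p)$, the result is $-\psi(x)/p$. So the non-zero singular values are $1$, with multiplicity one, and $1/p$, with multiplicity $p$.

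It follows that $P_mP_m'$ has only finitely many singular values, counted with multiplicity, above any positive bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relations}]
Take $m$ as in Lemma \ref{lem:almost} and let $\xi\in\cN_d$. Since $\xi$ is odd, we also have $\|\xi-P_m'\xi\|\leq\frac14\|\xi\|$. Hence $\|\xi-P_mP_m'\xi\|\leq\frac12\|\xi\|$, and so $\|P_mP_m'\xi\|\geq\frac12\|\xi\|$. A compact operator can be bounded below only on a finite dimensional subspace. Thus $\cN_d$ is finite dimensional, and Lemma \ref{lem:coboundary} completes the proof.
\end{proof}

\section{Generously transitive groups}\label{sec:generous}
The space $\cN_d$ depends on $d$, so we need to bound the depth of a pair which is not reversed.

\begin{prop}\label{prop:depth}
For every $t\geq1$ there is an integer $B\geq 1$ with the following property. If $G$ is admissible with $t(G)=t$ and reverses every pair whose depth divides $B$, then $G$ is generously transitive.
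\end{prop}

We begin with a local statement. For distinct points $x,y\in\bP^1(\Q_p)$, let $v(x,y)$ be the largest $j\geq0$ such that $x\equiv y\pmod{p^j}$. Note that an element of $K_p$ which interchanges two distinct points is an involution, and so is represented by a matrix of trace zero.

\begin{lem}\label{lem:local}
For every prime $p$ there is an integer $b_p\geq0$ with the following property. Let $H$ be a closed subgroup of $K_p$, and let $\Sigma\subseteq K_p$ be stable under conjugation by $H$. Assume that $\Sigma\cdot\Sigma\subseteq H$ and that $H\cup\Sigma$ is a group. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] every pair with $v(x,y)\leq b_p$ is interchanged by an element of $\Sigma$;
\item[(b)] $p\geq61$, the reduction of $H\cup\Sigma$ does not contain $\PSL_2(\F_p)$, and every pair with $v(x,y)=0$ is interchanged by an element of $\Sigma$.
\end{enumerate}
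Then every pair of distinct points is interchanged by an element of $\Sigma$.
\end{lem}

\begin{proof}
Put $q:=p$ if $p$ is odd, and $q:=8$ if $p=2$. Choose $m_p$ so that a residue class of $\bP^1(\Q_p)$ modulo $p^{m_p+1}$ has measure less than $[K_p:K_p(q)]^{-1}$. We take $b_p:=\max(3,m_p+1)$.

The group $H$ is transitive. Indeed, given $x$ and $x'$, choose $y$ congruent to neither of them modulo $p$. A product of two elements of $\Sigma$ sends $x$ to $y$ and then to $x'$.

First, we show that $\Sigma$ contains an involution with a fixed point in $\bP^1(\Q_p)$. An involution has one exactly when the negative of its determinant is a square.
\begin{itemize}
\item In case (a), let $\mat ab{c}{-a}\in\GL_2(\Z_p)$ represent an element of $\Sigma$ interchanging $0$ and $p^3$. Then $b=-ap^3$, and the negative of the determinant is $a(a-cp^3)$. This is a unit congruent to $a^2$ modulo $p^3$, so it is a square.
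\item In case (b), the reduction of $H\cup\Sigma$ is transitive on $p+1>60$ points. By Dickson's classification, it lies in the symmetry group of a $(p+1)$-gon. The only symmetry interchanging the two neighbors of a given vertex is the reflection fixing that vertex. Lift these two neighbors to $\bP^1(\Q_p)$, and take an element of $\Sigma$ interchanging the lifts. The negative of its determinant is a square modulo $p$, and hence a square.
\end{itemize}

Now fix $x$, and choose coordinates such that $x=0$. Since $H$ is transitive, $\Sigma$ contains an involution $s$ fixing $0$. It has the form $s(z)=-z/(1+cz)$ with $c\in\Z_p$.

Next, we find an element of $H_1:=H\cap K_p(q)$ which moves $0$ appreciably. Since $H_1$ is normal in $H$, its orbits all have the same measure, which is at least $[K_p:K_p(q)]^{-1}$. So there is $h\in H_1$ with $v_p(h(0))\leq m_p$. In case (b), the index $[H:H_1]$ is prime to $p$, while $H$ is transitive on the $p(p+1)$ points of $\bP^1(\Z/p^2\Z)$. Hence the orbits of $H_1$ on this set have size divisible by $p$, and we can choose $h$ with $v_p(h(0))=1$.

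Write $h=\exp(X)$ with $X\in qM_2(\Z_p)$, and let $\beta$ be the upper right entry of $X$. For $u\in\Z_p$, the element $h^u=\exp(uX)$ lies in $H$. Let $R$ be the ring of power series in $u$ over $\Z_p$ whose coefficients tend to $0$. By the Cayley--Hamilton theorem, the upper right entry of $X^n$ lies in $\beta q^{n-1}\Z_p$. Moreover $q^{n-1}/n!$ lies in $2p\Z_p$ for $n\geq2$ and tends to $0$. Therefore
$$
h^u\in\begin{pmatrix}1+2pR&\beta u(1+2pR)\\2pR&1+2pR\end{pmatrix}.
$$
In particular $v_p(\beta)=v_p(h(0))$. Since $\beta\in2p\Z_p$, we find successively
$$
h^{-u}(0)\in-\beta u(1+2pR),\qquad sh^{-u}(0)\in\beta u(1+2pR),\qquad h^ush^{-u}(0)\in2\beta u(1+pR).
$$
A series in $u+pR$ maps $\Z_p$ onto itself, by the contraction principle. So every $y\in2\beta\Z_p$ is the image of $0$ under one of the involutions $h^ush^{-u}\in\Sigma$.

Thus $\Sigma$ interchanges $x$ and $y$ whenever $v(x,y)\geq m_p+1$ in case (a), and whenever $v(x,y)\geq1$ in case (b). The remaining pairs are covered by the hypothesis.
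\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:depth}]
Let $B$ be the product of $p^{b_p}$ over the primes $p$ which are less than $61$ or divide $t$. We show that $G$ reverses every $(x,y)\in\cP_d$, by induction on the number of primes $p$ with $v_p(d)>v_p(B)$. If there is no such prime, this is the hypothesis.

Otherwise, let $p$ be such a prime. Let $H$ (resp.\ $\Sigma$) be the set of $p$-components of the elements of $G$ which fix (resp.\ interchange) $x_r$ and $y_r$ for all primes $r\neq p$. These satisfy the standing assumptions of Lemma \ref{lem:local}. We may replace $(x_p,y_p)$ by any pair $(x_p',y_p')$ with $v(x_p',y_p')\leq v_p(B)$ and apply the induction hypothesis. So every such pair is interchanged by an element of $\Sigma$. We have to prove the same for $(x_p,y_p)$.
\begin{itemize}
\item If $p<61$ or $p\mid t$, this is case (a) of Lemma \ref{lem:local}.
\item If $p\geq61$ and $G(p)$ does not contain $\PSL_2(\F_p)$, this is case (b).
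\item In the remaining case, $G(p)=\PGL_2(\F_p)$ because the determinant is surjective. Since $p\nmid t(G)$, we have $K_p\subseteq G$. As $\Sigma$ is not empty, $\Sigma=K_p$. This group acts transitively on $\cP_{d,p}$, so it interchanges $x_p$ and $y_p$. \qedhere
\end{itemize}
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For every admissible $G$, (1) implies (2) by the functional equation, and (2) implies (3) by Proposition \ref{prop:sign}.

There are only finitely many admissible groups with $t(G)=t$ and bounded index. Indeed, for such groups $G(p)=\PGL_2(\F_p)$ for all $p$ beyond a fixed bound, so their levels are supported on a fixed finite set of primes. A finite product of the groups $K_p$ has finitely many open subgroups of each index. It therefore suffices to show that (3) implies (1) when $[K:G]$ is large in terms of $t$. By Abramovich's theorem, the genus is then large as well.

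If $G$ is not transitive on $\bP^1(\Zh)$, then $J_G^e\neq0$ by Theorem \ref{thm:cusp}.

Suppose that $G$ is transitive but not generously transitive. Let $B$ be as in Proposition \ref{prop:depth}. The spaces $\cN_d$ with $d\mid B$ are finite dimensional and consist of locally constant functions. So they are fixed pointwise by a single group $K(n)$, where $n$ depends only on $t$. Put $c:=[K:K(n)]^{-1}$.

By Proposition \ref{prop:depth}, there are a divisor $d$ of $B$ and a $G$-orbit $\Omega\subseteq\cP_d$ which is different from its reverse $\Omega'$. By Proposition \ref{prop:orbits}, we have $\vol(\Omega)<c$ if $[K:G]$ is large. Every $K(n)$-orbit on $\cP_d$ has measure at least $c$. So the odd function
$$
\xi:=\one_\Omega-\one_{\Omega'}
$$
is not $K(n)$-invariant, and does not belong to $\cN_d$. By Theorem \ref{thm:relations}, $e(\xi)\neq0$.

By Lemma \ref{lem:boundary}, $e(\xi)$ lies in the subspace $H_1(X_G(\C),\R)$. Integration identifies this space with the dual of $H^0(X_G(\C),\Omega^1)$. Hence there are a newform $f$ and a differential $\eta\in\pi_f^G$ with $\int_{e(\xi)}\eta\neq0$. By Proposition \ref{prop:period}, $L(f,1)\neq0$, and so $J_G^e\neq0$.
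\end{proof}

\begin{rem}
We give an example on each side of the criterion. For a prime $p\geq7$, let $N_p\subset\PGL_2(\F_p)$ be the normalizer of a non-split torus, and let $\varepsilon_p$ be its quadratic character with kernel the torus.
\begin{enumerate}
\item For distinct primes $p,q\geq7$, let $G$ be the inverse image of the subgroup of $N_p\times N_q$ defined by $\big(\frac{\det g_p}{p}\big)=\varepsilon_q(g_q)$. This group is transitive, so the cusps of $X_G$ form a single Galois orbit. Two adjacent vertices of a polygon, or two vertices at distance $2$, are interchanged by exactly one symmetry. In $N_p$, the determinants of these two kinds of reflections lie in different square classes. So $G$ is not generously transitive, and $J_G$ has a non-zero quotient with finite Mordell--Weil group for all but finitely many $(p,q)$.
\item The subgroup $S_4\subset\PGL_2(\F_5)$ acts on $\bP^1(\F_5)$ as the rotation group acts on the vertices of an octahedron. It interchanges any two vertices, and every vertex is fixed by an involution. It follows that its inverse image in $K_5$ interchanges any two points of $\bP^1(\Q_5)$. The same holds for the inverse image of $N_p$ in $K_p$. By Proposition \ref{prop:sign}, every newform occurring in the Jacobian of $X_{S_4}(5)\times_{X(1)}X_{\mathrm{ns}}^+(p)$ has root number $-1$.
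\end{enumerate}
\end{rem}

\end{document}
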